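\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}

\title{Scattering for the Zakharov system in three dimensions in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove scattering for the 3D Zakharov system in the energy space $H^1\times L^2\times\dot H^{-1}$, for small Schr\"odinger data and wave data of any size. No symmetry, weight, angular regularity or low frequency condition is imposed. The proof combines trilinear estimates in the spaces $V^p$ with a quadrilinear estimate for the second iterate near the sonic resonance.
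\end{abstract}

\maketitle

\section{Introduction}
\noindent
The Zakharov system couples the envelope $u:\R^{1+3}\to\mathbb C$ of the electric field in a plasma to the ion density fluctuation $n:\R^{1+3}\to\R$. In normalized units it reads
\begin{equation}\label{Z}
\begin{cases}(i\partial_t+\Delta)u=nu,\\ (\partial_t^2-\Delta)n=\Delta|u|^2.\end{cases}\tag{Z}
\end{equation}
Put $N=n+i|D|^{-1}\partial_tn$. The mass $\int|u|^2$ and the energy $\int|\nabla u|^2+\frac12|N|^2+n|u|^2$ are conserved. We study data for which they are finite:
\[
(u_0,N_0)\in H^1\times L^2,\qquad\text{that is,}\qquad (u,n,\partial_tn)|_{t=0}\in H^1\times L^2\times\dot H^{-1}.
\]

By the work of Bourgain and Colliander \cite{BC}, see also \cite{GTV}, the system is locally well-posed in this space. The existence time depends only on the norm of the data, and regularity in $H^{k+1}\times H^k$ persists. Solutions are unique in $C_t(H^1\times L^2)$ by \cite{MN}. A global solution \emph{scatters} if $(e^{-it\Delta}u(t),e^{it|D|}N(t))$ converges in $H^1\times L^2$ as $t\to\pm\infty$.

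Guo and Nakanishi \cite{GN} proved scattering for small radial data. Their result was extended to radial data below the ground state in \cite{GNW}, and to radial data of critical regularity by Kato and Kinoshita \cite{KK}. Borges and Chan \cite{BoC} treated the closely related Klein--Gordon--Schr\"odinger system, again for radial data. Symmetry can be traded for localization, as in Hani, Pusateri and Shatah \cite{HPS}, or for angular regularity \cite{GLNW,Guo}. In four dimensions no such assumption is needed \cite{BGHN,CN}. In three dimensions, small data scattering in the whole energy space has remained open, as recorded recently in \cite{CN,GN2}. We resolve this problem, and we also allow the wave to be large.

\begin{thm}\label{main}
For every $R>0$ there is $\varepsilon_R>0$ such that, if
\[
\|N_0\|_{L^2}\le R,\qquad \|u_0\|_{H^1}\le\varepsilon_R,
\]
then the solution of \eqref{Z} is global and scatters in $H^1\times L^2$ as $t\to\pm\infty$. Moreover,
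\[
\sup_t\|u(t)-e^{it\Delta}u_0\|_{H^{9/8}}\les_R\|u_0\|_{H^1},\qquad
\sup_t\|N(t)-e^{-it|D|}N_0\|_{L^2}\les_R\|u_0\|_{H^1}^2 .
\]
\end{thm}

\subsection{Main difficulties and ideas of the proof}
The discussion in this subsection is heuristic. We have to control $\int nu_1\overline{u_2}\,dx\,dt$ globally in time. The papers \cite{GN,KK,BoC} use the enlarged range of radial Strichartz estimates. Without symmetry there are two obstructions.

The first is a scale invariant family of Knapp examples, attached to the resonances at which the three frequencies are parallel. We show that if two of the waves are free, then the Duhamel integrals over $M$ disjoint time intervals have total size $O(M^{1/2-\delta})$. This is better than orthogonality, and it gives a trilinear estimate in $V^p$ for some $p>2$. At wave frequency $\mu\ll1$ the estimate loses $\mu^{-\epsilon}$. The loss is harmless for the nonlinear part of the wave, because of the derivative in its equation.

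The second obstruction is specific to the energy space. The free part of the wave is only square summable over low frequencies. If $u$ travels at nearly the speed of sound, it sees this wave as a one dimensional potential in the critical space $L^2_t\dot H^{-1/2}_x$. In this \emph{sonic} regime there is no uniform improvement on $M^{1/2}$, and the iteration loses a logarithm.

We remove the logarithm by estimating the second iterate directly. In the quadrilinear form for this iterate, we pair each Schr\"odinger wave with the potential that multiplies the \emph{other} one. The two pairs have the same total momentum. The form thus becomes a singular integral between two surfaces of revolution, for which all scales can be summed without loss. The higher iterates are then controlled by the first two.

Several of the ideas have a history. That two iterated integrals control the others is the principle of Lyons' theory of rough paths \cite{Ly}, which Gubinelli \cite{Gub} applied to dispersive equations; we need a version in the strong operator topology. The cross pairing is familiar from bilinear $L^2$ and interaction Morawetz estimates, see \cite{PV}. Trilinear transversality was used in the local theory of \eqref{Z} in \cite{BH}. The summation over level sets in Section \ref{tri} follows \cite{KT}. The closest result to Section \ref{tri} is that of Bejenaru, Borges and Chan \cite{BBC}, who solve a 3D quadratic Schr\"odinger equation by transferring trilinear restriction estimates to $V^2$. Our argument does not use multilinear restriction theorems.

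\subsection{Outline of the paper}
Section 2 sets up the system and isolates the sonic region. Section 3 contains the function spaces and the linear theory. The trilinear estimates are proved in Section 4 and the quadrilinear estimates in Section 5. Theorem \ref{main} is deduced in Section 6.

\section{Preliminaries}
\subsection{Notation}
We write $\|\cdot\|$ for $L^2$ norms and operator norms. The constants $C$ (large) and $\delta$ (small) may change from line to line. We fix a small $c>0$, and then $\mu_0\ll c^2$. A \emph{family} is a collection of $M\ge2$ bounded time intervals $I_1,\dots,I_M$ with disjoint interiors. For a nondecreasing function $\Omega$, its increment over $I$ is $\Omega(I)$. In time, $\hat F(\sigma)=\int e^{-it\sigma}F\,dt$.

Schr\"odinger frequencies have dyadic sizes $\lambda_1,\lambda_2\ge1$, where size $1$ includes all lower frequencies. We put $\lambda=\max\lambda_i$ and $\lambda_*=\min\lambda_i$. The wave frequency $\eta$ has dyadic size $\mu>0$ and direction $\omega=\eta/|\eta|$.

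\subsection{Setup of the system and resonance analysis}
The wave equation becomes $(i\partial_t-|D|)N=|D||u|^2$, with $n=\operatorname{Re}N$. Define
\[
\Phi=|\xi+\eta|^2-|\xi|^2-|\eta|,\qquad
\Lambda^m_t(z_1,z_2,z_3)=\iint e^{it\Phi}m(\xi,\eta)z_1(\xi)z_2(\xi+\eta)z_3(\eta)\,d\xi\,d\eta,
\]
and omit $m$ when $m=1$. The profiles $f=\mathcal F_xe^{-it\Delta}u$ and $\nu=\mathcal F_xe^{it|D|}N$ satisfy
\begin{equation}\label{sys}
i\partial_tf=A[\nu]f,\qquad \la i\partial_t\nu,h\ra=2c_0\overline{\Lambda_t(f,\bar f,|\eta|h)},
\end{equation}
where $c_0>0$ is a normalizing constant and
\[
\la A^m[\nu](t)f,g\ra=c_0\Lambda^m_t(f,\bar g,\nu)+c_0\overline{\Lambda^m_t(g,\bar f,\nu)}.
\]
If we write
\begin{equation}\label{w}
\eta=r\omega,\qquad \xi=\tfrac{1-r}2\omega+w,\qquad \xi+\eta=\tfrac{1+r}2\omega+w,
\end{equation}
then $\Phi=2r\,w\cdot\omega$. The velocities $2\xi$, $2(\xi+\eta)$, $\omega$ lie on a line exactly when $w\times\omega=0$. So the degenerate resonances are given by $w=0$.

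To cut out the sonic region, take a finite smooth partition of unity $\beta_\alpha$ on $S^2$, with $|\omega-e_\alpha|\le c/20$ on the support of $\beta_\alpha$. Let $\chi_\alpha$ be a bump function equal to $1$ for $|2\xi-e_\alpha|\le c/5$ and supported in $|2\xi-e_\alpha|\le c/4$. Set
\[
m^\sharp=\sum_\alpha\beta_\alpha(\omega)\chi_\alpha(\xi)\chi_\alpha(\xi+\eta),\qquad m^\flat=1-m^\sharp .
\]
Then $|2\xi-\omega|\ge c/10$ on the support of $m^\flat$, provided $|\eta|\les\mu_0$.

\subsection{Two $L^2$ lemmas}
\begin{lemma}\label{V2}
If $F$ takes values in a Hilbert space and $\hat F$ is supported in $|\sigma|\ge d$, then $\sum_j\|\int_{I_j}F\|^2\les d^{-1}\|F\|_{L^2_t}^2$ for every family.
\end{lemma}
\begin{proof}
For $|I_j|\le1/d$ use Cauchy--Schwarz. For the other intervals, take the primitive $G$ with $\|G\|_{L^2_t}\le d^{-1}\|F\|_{L^2_t}$ and use $\sup_{I_j}\|G\|^2\les\int_{I_j}(d\|G\|^2+d^{-1}\|F\|^2)$.
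\end{proof}

The next lemma is the standard bound for operators with rotational curvature \cite[Chapter XI]{St}.

\begin{lemma}\label{radon}
Let $D\ge1$, $K\ge2$, and let $\chi$ be a bump function on $|s|\sim1$. Let $a(y,y')$ be supported in a unit ball of $\R^2\times\R^2$ and let $G(y,y')$ be real. Suppose that $a$, $\nabla G$ and sufficiently many of their derivatives are bounded by $K$, and that
\[
\mathcal R(G)=\det\begin{pmatrix}0&G_{y'}\\G_y&G_{yy'}\end{pmatrix}
\]
satisfies $|\mathcal R(G)|\ge1/K$ on the support of $a$. Then the operator with kernel $D\hat\chi(DG)a$ has norm $\les K^CD^{-1/2}$.
\end{lemma}
\begin{proof}
The region $|G|\ge K^{-C}$ contributes $K^{C'}D^{-1}$. Elsewhere write
\[
\hat\chi(DG)=\iint e^{-iDss'G}\chi(ss')s'\beta(s')\,ds\,ds',\qquad \beta\in C_c^\infty(1,2),\quad\textstyle\int\beta=1.
\]
The phase $ss'G$ has nondegenerate mixed Hessian in $(s,y)$ and $(s',y')$. On pieces of diameter $K^{-C}$, integration by parts bounds the $TT^*$ kernel of the corresponding operator on $\R^3$ by $K^{C'}\la D|x-x'|\ra^{-4}$. Its norm is therefore $\les K^{C'}D^{-3/2}$.
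\end{proof}

\section{Resolution spaces}
\subsection{The spaces $V^p$}
For a right-continuous $L^2$-valued function $z$ on a compact interval, let
\[
\|z\|_{V^p}=\sup_t\|z(t)\|+\sup_{t_0<\dots<t_M}\Big(\sum_j\|z(t_j)-z(t_{j-1})\|^p\Big)^{1/p}.
\]
We use the Koch--Tataru decomposition \cite[Proposition 2.5]{HHK}:
\begin{equation}\label{steps}
z=\sum_{k\ge0}z_k,\qquad z_k\text{ a step function with $O(2^k)$ steps},\qquad \sup_t\|z_k\|\les2^{-k/p}\|z\|_{V^p}.
\end{equation}
Any of the three slots of $\Lambda^m_t$ may be chosen as the \emph{output}. Given inputs $z,z'$ in the other two slots, $\cB^m_t(z,z')\in L^2$ represents the resulting linear functional, and $\cB^m_I=\int_I\cB^m_t\,dt$.

\begin{lemma}\label{transfer}
Suppose that for each output and each family
\[
\sum_j\|\cB^m_{I_j}(z,z')\|\le\mathfrak aM^{1/2-\delta}\|z\|\|z'\|.
\]
If $1/p>1/2-\delta/3$, then $|\int\Lambda^m_t(z_1(t),z_2(t),z_3(t))\,dt|\les\mathfrak a\prod\|z_i\|_{V^p}$. If one or two of the $z_i$ are constant in time, only the other slots are needed as outputs.
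\end{lemma}
\begin{proof}
Consider step functions bounded by $1$, with $M_1\le M_2\le M_3$ steps. Take the last one as output and pass to the common refinement $\{I_j\}$. Let $z_a,z'_b$ be the values of the inputs. With independent random signs, every $\|\cB_{I_j}(z_a,z'_b)\|$ is at most $\mathbb E\|\cB_{I_j}(\sum\pm z_a,\sum\pm z'_b)\|$. Hence the integral is
\[
\les\mathfrak a(M_1M_2)^{1/2}M_3^{1/2-\delta}\le\mathfrak a(M_1M_2M_3)^{1/2-\delta/3}.
\]
Now sum using \eqref{steps}.
\end{proof}

\subsection{Linear theory}
Let $A(t)$ be a norm continuous family of bounded self-adjoint operators on $L^2$. The unitary propagator of $i\partial_tf=Af$ across $I$ is $U_I=1+\sum_{n\ge1}U^n_I$, where
\[
U^n_I=(-i)^n\int_{t_1<\dots<t_n,\ t_i\in I}A(t_n)\cdots A(t_1).
\]

\begin{prop}\label{rough}
Given $p>2$ and $\delta>0$, the following holds for small $\epsilon>0$. Let $\Omega$ be continuous and strictly increasing, with total increment at most $R$. Suppose that whenever a family satisfies $\max\Omega(I_j)\le a$, and $\|f\|\le1$,
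\begin{equation}\label{H}
\Big(\sum_j\|U^1_{I_j}f\|^2\Big)^{1/2}\le RM^\epsilon,\qquad
\Big(\sum_j\|U^2_{I_j}f\|^2+\|(U^2_{I_j})^*f\|^2\Big)^{1/2}\le RM^\epsilon a^\delta.
\end{equation}
Then on any interval $[t_0,T]$, solutions of $i\partial_tf=Af+F$ with $F\in L^1_tL^2$ satisfy
\begin{equation}\label{lin}
\|f\|_{V^p}\les_R\|f(t_0)\|+\sup_{\|g\|_{V^p}\le1}\Big|\int\la F,g\ra\,dt\Big|.
\end{equation}
\end{prop}
\begin{proof}
We first take $F=0$. Since $(U^1_I)^2=U^2_I+(U^2_I)^*$, we have $\|U^1_I\|\les_R\Omega(I)^{\delta/2}$. Split time into $O_R(1)$ intervals on which $\Omega$ varies little, and replace $(\epsilon,\delta)$ by $(2\epsilon,\delta/2)$. We may then assume that $a\le1$ and that the two constants $R$ in \eqref{H} are $c_1=\gamma$ and $c_2=\gamma^2$, with $\gamma$ as small as we wish.

We claim that for $n\ge3$ the operators $U^n$ obey the second bound in \eqref{H}, with constants $c_n\le C\sum_{i=1}^{n-1}c_ic_{n-i}$. Bisect $I$ repeatedly with respect to $\Omega$. Let $\mathcal D_k(I)$ be the $k$-th generation, and let $J_-,J_+$ be the halves of $J$. Since $\|U^n_J\|=O(|J|^n)$, splitting the domain of integration gives
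\[
U^n_I=\sum_{k\ge0}\sum_{J\in\mathcal D_k(I)}\sum_{i=1}^{n-1}U^i_{J_+}U^{n-i}_{J_-}.
\]
Pair $U^n_{I_j}f$ with $g_j$, where $\sum\|g_j\|^2=1$. Move $U^i_{J_+}$ onto $g_j$ and apply Cauchy--Schwarz in $(j,J)$. One of $i,n-i$ is at least $2$, so generation $k$ contributes at most
\[
\sum_ic_ic_{n-i}(2^kM)^\epsilon2^{(k+1)\epsilon}(2^{-k}a)^\delta .
\]
This is summable if $2\epsilon<\delta$. Adjoints are treated in the same way, which proves the claim. Thus $c_n\le(C\gamma)^n$ and
\begin{equation}\label{Ufix}
\Big(\sum_j\|(U_{I_j}-1)f\|^2\Big)^{1/2}\les\gamma M^\epsilon\|f\|.
\end{equation}

Let $f(t)$ be a solution of norm one. Let $S_l$ be the supremum of the $\ell^2$ norms of its increments over partitions into at most $2^l$ intervals. For such a partition, $f(t_{j-1})$ is $f(t_0)$ plus at most one increment from each generation of dyadic blocks of indices. An increment of generation $k$ is used by $2^{l-k}$ indices $j$. Since $f(t_j)-f(t_{j-1})=(U_{I_j}-1)f(t_{j-1})$, \eqref{Ufix} gives
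\[
S_l\les\gamma2^{l\epsilon}+\gamma\sum_{k\le l}2^{(l-k)\epsilon}S_k .
\]
For small $\gamma$, induction yields $S_l\les2^{2l\epsilon}$. So the $j$-th largest increment in any partition is $O(j^{2\epsilon-1/2})$. This proves \eqref{lin} for $F=0$, provided $p(\frac12-2\epsilon)>1$.

Write $U(t)=U_{[t_0,t]}$. It follows that $\|Ug\|_{V^p}\les_R(\sum\|g_j\|^p)^{1/p}$ for a step function $g$ with values $g_j$. For general $F$, the function $h=U^*f$ solves $i\partial_th=U^*F$. By duality, $\|h\|_{V^{p'}}$ is bounded by the right side of \eqref{lin}. Apply \eqref{steps} to $h$ and sum $\|Uh_k\|_{V^p}\les_R2^{k/p-k/p'}\|h\|_{V^{p'}}$.
\end{proof}

\section{Trilinear estimates}\label{tri}

\begin{prop}\label{trilinear}
For every small $\epsilon>0$ there is $p_0>2$ with the following properties. Let $z_1,z_2$ have frequencies $\lambda_1,\lambda_2$, and let $\|z_i\|_{V^{p_0}}\le1$ for $i=1,2,3$.
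\begin{enumerate}
\item[(i)] If $z_3$ has frequency $\mu$, then
\[
\Big|\int\Lambda_t(z_1,z_2,z_3)\,dt\Big|\les(\lambda+\mu^{-1})^\epsilon\lambda^{-1}\lambda_*^{1/2}.
\]
If $\lambda_*\ll\lambda$ and the two high frequency factors are constant in time, the bound improves to $\lambda^{\epsilon-3/2}\lambda_*$.
\item[(ii)] If $z_3$ is constant in time and supported in $|\eta|\le\mu_0$, then $|\int\Lambda^{m^\flat}_t(z_1,z_2,z_3)\,dt|\les\lambda^{\epsilon-1/2}$.
\end{enumerate}
\end{prop}

\subsection{Bilinear estimates}
\begin{lemma}\label{bil}
Let $|m|\le1$ be supported at frequencies $(\lambda_1,\lambda_2,\mu)$, and let $F(t)=\cB^m_t(z,z')$ with unit inputs.
\begin{enumerate}
\item[(a)] For a Schr\"odinger output, $\|F\|_{L^2_tL^2}\les\mu\lambda^{-1/2}$.
\item[(b)] For every output and every $d>0$, $\int_{|\sigma|\le d}\|\hat F(\sigma)\|^2d\sigma\les d/\lambda$.
\item[(c)] If $\lambda_*\ll\lambda$, then $|\Phi|\sim\lambda^2$ and $\|F\|_{L^2_tL^2}\les\lambda_*^{1/2}$. For the low frequency output the bound is $\lambda_*\lambda^{-1/2}$.
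\end{enumerate}
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $\|F\|^2_{L^2_tL^2}\les\sup\int\delta(\Phi-\sigma)$, where the output frequency is held fixed in the integral. In (c) this is $O(\lambda_*)$ for the high frequency Schr\"odinger output, as $\pm\Phi$ is uniformly convex in the low frequency. For the other two outputs it is $O(\lambda_*^2/\lambda)$, after decomposing the inputs into cubes of side $\lambda_*$.

For (a), let $P$ be the output frequency and use polar coordinates for $\eta$ about $P$. If $|P|\gtrsim\lambda$, integration in the polar angle gives $\mu^2/\lambda$. If $|P|,\mu\ll1$, radial integration gives $\mu^2$. In the remaining case $\mu\gtrsim\lambda$. We may then replace the inputs by their absolute values and $m$ by $1$, and use $L^\infty_tL^3_x\times L^2_tL^6_x$.

For (b), split $m$ according to the octant containing $\xi\times\omega$, and take the wave as output. Write $|\hat F(\sigma,\eta)|^2$ as a double integral in $\xi,\xi'$. By symmetry, the product of the four inputs may be replaced by $|z(\xi)z'(\zeta)|^2$, where $\zeta=\xi'+\eta$. With $a=\zeta-\xi$ and $b=\zeta+\xi$, integration in $|\eta|$ gives
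\begin{equation}\label{CS}
\|\hat F(\sigma)\|^2\les\iint|z(\xi)z'(\zeta)|^2\int_O\delta\Big(b\cdot\omega-1-\frac{\sigma}{a\cdot\omega}\Big)d\omega\,d\xi\,d\zeta,
\end{equation}
where $O=\{a\cdot\omega\sim\mu,\ |a\times\omega|\le|b\times\omega|\}$.

For $|\sigma|\ll\mu^2$ the inner integral is $O(1/(|a|+|b|))$, even if $1$ is replaced by another constant. Indeed, along meridians from $b$ the argument of $\delta$ has derivative $\sim|b\times\omega|$ and $O(1)$ zeros. This gives $O(1/|b|)$. If $|a|\gg|b|$, then $|b\times\omega|\sim\rho:=|b\times a|/|a|$ on $O$, and $O$ lies in a cap of radius $O(\rho/|a|)$. The zero set is an algebraic curve of bounded degree, so its length there is $O(\rho/|a|)$. This gives $O(1/|a|)$.

We have $|a|+|b|\gtrsim\lambda$ unless $\lambda\sim1$ and $|b|\le1/2$. In that case the inner integral vanishes for $|\sigma|\ll\mu$, and its integral in $\sigma$ is $O(\mu)$. Hence $\|\hat F(\sigma)\|^2\les1/\lambda$ for $|\sigma|\ll\mu^2$. By duality this holds for every output, and with (a) it proves (b) for Schr\"odinger outputs. For the wave output, integrate \eqref{CS} over $|\sigma|\le d$. Outside the exceptional case just treated, the bound for $\sigma=0$ gives $\mu|\{\omega\in O:|b\cdot\omega-1|\les d/\mu\}|\les d/\lambda$.
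\end{proof}

\subsection{Decomposition into boxes}
We treat two settings together. Each has a parameter $K$, and $X\lea Y$ means $X\les K^CY$. We decompose smoothly $m=\sum_\kappa m_\kappa$ over dyadic $\kappa\le1$, and then $m_\kappa=\sum_bm_b$. On the support of $m_b$, the frequency in slot $i$ lies in a set $Z^i_b$ of measure $\lea\kappa^{d_i}$.

\emph{Setting I.} Here $m$ is a smooth cutoff to frequencies $(\lambda_1,\lambda_2,\mu)$ and $K=2(\lambda+\mu^{-1})$. In the notation \eqref{w}, $m_\kappa$ localizes to $(|w\times\omega|^4+|w\cdot\omega|^2)^{1/4}\sim\kappa$, with all larger values included in $\kappa=1$. The piece $m_b$ localizes to $|\omega-\omega_b|\les\kappa$ and $|r-r_b|\les\kappa^2$. The $Z^i_b$ are plates of dimensions $K^C(\kappa^2\times\kappa\times\kappa)$ with normal $\omega_b$, centered at $\frac{1-r_b}2\omega_b$, $\frac{1+r_b}2\omega_b$ and $r_b\omega_b$. Thus $d_i=4$. We call slot $1$ \emph{exceptional}.

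\emph{Setting II.} Here $m$ is $m^\flat$ times a smooth cutoff to $\la\xi\ra\sim\lambda$, $|\eta|\les\mu_0$ and $\la\Phi/|\eta|^2\ra\sim\Gamma$, with $\Gamma\ge1$ dyadic. We set $K=2\lambda\Gamma$ and use only Schr\"odinger outputs. The piece $m_\kappa$ localizes to $|\eta|\sim\kappa$, and $m_b$ to $|\xi-\xi_b|\les\kappa$. Then $Z^1_b,Z^2_b$ are cubes and
\[
Z^3_b=\{|\eta|\sim\kappa,\ |2\xi_b\cdot\omega-1|\les\Gamma\kappa,\ |2\xi_b-\omega|\ge c/20\}.
\]
Thus $(d_i)=(3,3,4)$. We call slot $3$ exceptional.

In the two other slots the sets $Z^i_b$ of a given scale have overlap $\lea1$. In the exceptional slot,
\begin{equation}\label{overlap}
\#\{b':|Z_b\cap Z_{b'}|\ge\kappa^4/T\}\lea T^C\qquad(T\ge1).
\end{equation}
In Setting I this holds because plates at angle $d\kappa$ meet in measure $\lea\kappa^4/d$. In Setting II it is trivial unless $\Gamma\kappa\ll c^2$. In that case the directions in $Z_b$ lie near a circle of radius $\sim1$. If $|\xi_b-\xi_{b'}|=d\kappa$, the condition $|(\xi_b-\xi_{b'})\cdot\omega|\les\Gamma\kappa$ selects a fraction $\lea d^{-1/2}$ of that circle.

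For a function $z$ in slot $i$, set
\[
\|z\|_b=\|z\|_{L^2(Z^i_b)},\qquad \alpha_b(z)=\kappa^{-d_i/2}\|z\|_{L^1(Z^i_b)}.
\]
Suppose $\|z\|\le1$ in the exceptional slot and $\alpha_b(z)\ge\rho$ for $L$ boxes. By \eqref{overlap},
\[
(L\rho)^2\le\kappa^{-4}\Big\|\sum\1_{Z_b}\Big\|^2\le L^2/T+CL(KT)^C.
\]
Taking $T=2\rho^{-2}$ we obtain
\begin{equation}\label{heavy}
\#\{b:\alpha_b(z)\ge\rho\}\lea\rho^{-C}\qquad(0<\rho\le1).
\end{equation}

In a Schr\"odinger slot, let $\chi_b$ be a bump function adapted to $Z^i_b$ and equal to $1$ on the frequencies occurring in $m_b$. The \emph{packets} are
\[
\phi_{b,t,x}(\xi)=\kappa^{-d_i/2}\chi_b(\xi)e^{\pm it|\xi|^2+ix\cdot\xi},
\]
with $+$ in slot $1$ and $-$ in slot $2$. Van der Corput's lemma along a long side of $Z^i_b$ gives, for packets of the same scale,
\begin{equation}\label{packet}
|\la\phi_{b,t,x},\phi_{b',t',x'}\ra|\lea\la\kappa^2(t-t')\ra^{-1/2}.
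\end{equation}

\subsection{Trilinear estimates -- one box}
We abbreviate $\cB^{m_b}$ and $\cB^{m_\kappa}$ to $\cB^b$ and $\cB^\kappa$.

\begin{lemma}\label{box}
For every family,
\[
\sum_j\|\cB^b_{I_j}(z,z')\|\lea M^{1/2-\delta}\|z\|_b\|z'\|_b,\qquad
\Big(\sum_j\|\cB^b_{I_j}(z,z')\|^2\Big)^{1/2}\lea s_b^\delta\|z\|_b^{1-\delta}\|z'\|_b .
\]
Here $z$ is either input and $s_b=\alpha_b(z)$. If $z$ is a Schr\"odinger input and $T\ge1$, one may instead take
\[
s_b=T^{-1}\|z\|_b+\sup\big\{|\la z,\phi_{b,t,x}\ra|:x\in\R^3,\ \operatorname{dist}(t,{\textstyle\bigcup I_j})\le T\kappa^{-2}\big\}.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: rescaling.} Take $\kappa^{-2}$ as the unit of time. In Setting I, center the plates and dilate by $(\kappa^{-2},\kappa^{-1},\kappa^{-1})$. The three velocities at the centers are parallel to $\omega_b$, so the new phases have derivatives $\lea1$. In Setting II, apply the Galilean transformation moving $\xi_b$ to $0$ and dilate by $\kappa^{-1}$. The wave then lives on the hypersurface
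\[
\{|\eta|-2\xi_b\cdot\eta=\kappa\tau,\quad |\eta|\sim1,\quad|\tau|\les\Gamma\}.
\]
It is smooth with bounds $\lea1$, since $|\omega-2\xi_b|\gtrsim1$.

In both settings the estimates are invariant up to $K^C$, if inputs are measured in $L^2$ of surface measure. Cut the surfaces into patches of diameter $K^{-C}$ and expand $m_b$ in a Fourier series. We are reduced to integrals of
\[
F(t)=e^{-it\phi(D)}(u_1u_2)(t).
\]
Here $\phi$ is the phase of the output, $u_i$ has a unit density $g_i$ on a patch $S_i\subset\R^4$, and $u_1$ is a Schr\"odinger wave. The $L^\infty_x$ norm of the wave coming from $z$ is $\lea s_b/\|z\|_b$, at all times or at the times occurring in $s_b$.

Put $H(\tau,\xi)=\tau-\phi(\xi)$. On each pair of patches one of the following holds.
\begin{itemize}
\item[(N)] $|H(p_1+p_2)|\ge K^{-C}$ for $p_i\in S_i$.
\item[(T)] The normals of $S_1,S_2$ and $\nabla H$ have wedge product $\ge K^{-C}$, and $|\nabla^2H(e,e)|\ge K^{-C}$ for the unit vector $e$ orthogonal to them.
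\end{itemize}
Indeed, suppose (N) fails. In Setting I we have $|w\times\omega|\gtrsim\kappa$. The velocity differences span a parallelogram of area $4|\eta\times w|\gtrsim\mu\kappa$, and rescaling multiplies this area by at least $\kappa^{-1}$. In Setting II the vector $\omega-2\xi$ has length $\gtrsim1$ and is almost orthogonal to $\eta$, which again gives independence. In both settings $e$ corresponds to the spatial direction orthogonal to $\xi$ and $\eta$. The original phases have second derivative $2$ or $1/|\eta|$ in this direction. Rescaling stretches it by $\sim\kappa^{-1}$, because in Setting I its $\omega_b$ component is $O(\kappa)$. So (T) holds.

\textbf{Step 2: a bilinear bound.} We claim that, with $q=24/13<2$,
\begin{equation}\label{Lq}
\|F\|_{L^q_tL^2}\lea1,\qquad \|F(t)\|\lea\min_i\|u_i(t)\|_\infty^\delta .
\end{equation}
In Setting I with $\kappa\ge K^{-C}$, the first bound follows from the Strichartz spaces $L^{8/3}_tL^4_x$ and $L^4_{t,x}$ and Bernstein's inequality. Otherwise there are coordinates $x=(x_1,y)$ in which the $x_1$ velocities of $u_1,u_2$ are separated. In Setting I the axis is $\omega_b$, and the velocities are two of $1$, $1\pm r_b$, up to $O(K^C\kappa^2)$. In Setting II the axis is along $\omega-2\xi_b$. Then
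\[
\|u_1u_2\|_{L^2_{t,x_1}L^1_y}\lea1,\qquad \|u_1\|_{L^4_tL^2_{x_1}L^\infty_y}\lea1,\qquad \|u_2\|_{L^3_tL^\infty_x}\lea1 .
\]
For the first, use Cauchy--Schwarz and Plancherel in $y$, and the $L^2$ bilinear estimate for transversal plane curves. The other two follow by $TT^*$. The Schr\"odinger kernel factors into a function of $y$ of size $\lea\la t\ra^{-1}$ and a function of $x_1$ with $L^1$ norm $\lea\la t\ra^{1/2}$. The kernel for $u_2$ is $\lea\la t\ra^{-1}$. To see this in Setting II, use a majorant in $\tau$ with compactly supported Fourier transform. For large $t$ the kernel is then an average of $\kappa^{-1}$ times wave kernels at times $\sim t/\kappa$. H\"older's inequality gives the first part of \eqref{Lq}, since $\frac2q=\frac12+\frac14+\frac13$.

The surface $S_2$ has a nonvanishing principal curvature. Its kernel at time zero is therefore $\lea\la x\ra^{-1/2}\in L^7$, and $\|u_2(t)\|_{14}\lea1$. The second part of \eqref{Lq} follows from H\"older's inequality in $L^2\times L^\infty$ and $L^{7/3}\times L^{14}$.

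\textbf{Step 3: decay of correlations.} Assume (T). For dyadic $D\ge2$ and a bump function $\chi$ on $|s|\sim1$, set
\[
T_D(I)=\iint_{I\times I}\chi\Big(\frac{t-t'}D\Big)\la F(t),F(t')\ra\,dt\,dt' .
\]
We claim that
\begin{equation}\label{TD}
\sum_j|T_D(I_j)|\lea D^{-1/4}.
\end{equation}
Partition time into intervals $J$ of length $D$. Only $|I_j|\gtrsim D$ contributes, so each $J$ meets $O(1)$ relevant $I_j$. It suffices to sum over $J$ the same expression with $t,t'$ restricted to two subintervals of $CJ$. Mollify their indicator functions at scale $D^{-2}$. Since $F$ has time frequencies $\lea1$, we have $\sum_J\sup_J\|F\|^2\lea1$, and the total error is $\lea D^{-1}$. The mollified cutoffs have Fourier transforms of $L^1$ norm $O(\log D)$.

Expand $\la F(t),F(t')\ra$ in $p_1,p_2,p_1',p_2'$ and put $\Psi=g_1(p_1)\overline{g_2(p_2')}$. Let $W$ be the intersection of the tangent spaces of $S_1,S_2$ at their centers. Use as coordinates $(E,P)=p_1-p_2'\in\R\times\R^3$ and the projection $y$ of $p_1$ on $W$. The pair $(p_1',p_2)$ has coordinates $(E',P,y')$ with the same $P$, and
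\[
\la F(t),F(t')\ra=\int e^{it'(E-E')+i(t-t')G}a\,\Psi(E,P,y)\overline{\Psi(E',P,y')},\qquad G=H(p_1+p_2),
\]
with a smooth compactly supported amplitude $a$. At the center, $G_y=G_{y'}=dH|_W$ and $G_{yy'}=\nabla^2H|_W$. Hence
\[
|\mathcal R(G)|=\big|dH|_W\big|^2\,|\nabla^2H(e,e)|\ge K^{-C}
\]
there, and a similar bound holds on the whole patch.

If the time cutoffs are replaced by exponentials, the time integrals fix $E-E'$ and produce $D\hat\chi(-D(G+\sigma))$ with $\sigma$ constant. By Lemma \ref{radon}, the form attached to $J$ has norm $\lea D^{-1/2}\log^2D$ as a form in $\Psi$. Finally write $\Psi=\sum_{J'}\Psi_{J'}$, where $\Psi_{J'}$ is a superposition of the $e^{-isE}$ with $s\in J'$. If $\operatorname{dist}(J,J')\ge K^CD$, integration by parts in $E$ or $E'$ gains any power of this distance. As the $\Psi_{J'}$ are orthogonal, we may sum over $J$. This proves \eqref{TD}.

\textbf{Step 4: conclusion.} For every $D\ge1$,
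\begin{equation}\label{split}
\Big\|\int_{I_j}F\Big\|\lea D\Big(\int\vartheta_j\|F\|^qdt\Big)^{1/q}+e_j,\qquad \sum e_j^2\lea D^{-1/4},\qquad\sum\vartheta_j\lea1,
\end{equation}
where $\sum\vartheta_j$ decays rapidly away from $\bigcup I_j$. In case (T) take $\vartheta_j=\1_{I_j}$, expand the square, and use H\"older for $|t-t'|\les D$ and \eqref{TD} for the rest. In case (N) we have $F=F*k$ with $k$ rapidly decreasing and of mean zero. Take $e_j=0$ and $\vartheta_j(t)=|\int_{I_j}k(s-t)ds|$, which has $L^1$ norm $\lea1$.

Summing \eqref{split} gives $DM^{1-1/q}+M^{1/2}D^{-1/8}$. Optimizing $D$ proves the first estimate. The bound \eqref{split} also holds with $2$ in place of $q$. For $\|z\|_b=1$, \eqref{Lq} gives $\sum_j\int\vartheta_j\|F\|^2\lea s_b^{\delta}$. Optimizing $D$ proves the second estimate.
\end{proof}

\subsection{Trilinear estimates -- summation}
In Setting I let $\mathfrak a=\lambda^{-1}\lambda_*^{1/2}$, or $\mathfrak a=\lambda^{-3/2}\lambda_*$ if the output has frequency $\lambda_*\ll\lambda$. In Setting II let $\mathfrak a=(\lambda\Gamma)^{-1/2}$.

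\begin{lemma}\label{scale}
For inputs of norm at most one, uniformly in $\kappa$,
\begin{enumerate}
\item[(a)] $\|\cB^\kappa_I(z,z')\|\lea(\sup_bs_b)^\delta$;
\item[(b)] $\sum_j\|\cB^\kappa_{I_j}(z,z')\|\lea M^{1/2-\delta}$;
\item[(c)] $(\sum_j\|\cB^\kappa_{I_j}(z,z')\|^2)^{1/2}\les\mathfrak a\log(KM)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Test against a unit vector. Call $b$ light if the function in the exceptional slot has $\alpha_b<\rho$. Use Lemma \ref{box} with that function as an input, and Cauchy--Schwarz in the other two slots. The light boxes contribute $\lea\rho^\delta$. By \eqref{heavy}, the others contribute $\lea\rho^{-C}\sup s_b^\delta$. Optimize $\rho$.

(b) If the output is exceptional, sum the first estimate of Lemma \ref{box} over $b$. Otherwise the outputs of different boxes are almost orthogonal. The light boxes then contribute $\lea M^{1/2}\rho^\delta$ by the second estimate, and the others $\lea\rho^{-C}M^{1/2-\delta}$. Optimize $\rho$.

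(c) If $\lambda_*\ll\lambda$ or $\Gamma\gg1$, use Lemma \ref{V2} with Lemma \ref{bil}(c) or (a). Otherwise $\mathfrak a\sim\lambda^{-1/2}$. Let $z$ be a Schr\"odinger input and $\rho=(KM)^{-C}$. Repeatedly subtract the orthogonal projection on a packet whose pairing with the remainder exceeds $\rho$. This gives
\[
z=z^0+\sum_{i\le L}c_i\phi_i,\qquad L\lea\rho^{-2},\quad |c_i|\le\rho^{-1},\quad \|z^0\|\le1,\quad\sup_\phi|\la z^0,\phi\ra|\le\rho .
\]
By (a), $z^0$ is negligible. Let $t_i$ be the time of $\phi_i$, and let $T=\rho^{-C'}$ with $C'$ large. For each component $W$ of $\bigcup_i\{|t-t_i|\le2T\kappa^{-2}\}$, put $z_W=\sum_{t_i\in W}c_i\phi_i$. By \eqref{packet} the $z_W$ are orthogonal up to negligible errors, so $\sum\|z_W\|^2\les1$. By (a) and \eqref{packet}, $\cB^\kappa_I(z_W,z')$ is negligible if $I$ is disjoint from $W$. Hence, up to an error $O((KM)^{-10})$,
\[
\cB^\kappa_{I_j}(z,z')=\int\psi(t)\,\cB^\kappa_t\Big(\sum_{W\subset I_j}z_W,z'\Big)dt+\sum_{W\not\subset I_j}\cB^\kappa_{I_j\cap W}(z_W,z').
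\]
Here $\psi$ is a dilate of a fixed bump function, equal to $1$ on every $W$.

By Lemma \ref{bil}(b), the first term is $\les\mathfrak a\|\sum_{W\subset I_j}z_W\|$, which is square summable in $j$. The second has at most two nonzero summands. For fixed $W$, split $\cB^\kappa_t(z_W,z')$ into time frequencies $\les1/|W|$ and $O(\log KM)$ dyadic pieces; recall that $|\Phi|\lea\kappa^2$. Apply Cauchy--Schwarz to the first part and Lemma \ref{V2} to the others. Lemma \ref{bil}(b) gives
\[
\sum_j\|\cB^\kappa_{I_j\cap W}(z_W,z')\|^2\les\mathfrak a^2\log^2(KM)\|z_W\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{trilinear}]
Decompose a unit input by decreasing rearrangement as $z=\sum_{k\in\mathbb Z}z^k$, with
\[
|\operatorname{supp}z^k|\le2^k,\qquad |z^k|\le2^{-k/2}a_k,\qquad\sum a_k^2\les1.
\]
If $2^k=2^l\kappa^{d_i}$, then $\alpha_b(z^k)\lea2^{-|l|/2}a_k$. Do the same for $z'$. By Lemma \ref{scale}, the contribution of $(\kappa,l,l')$ to $\sum_j\|\cB^m_{I_j}(z,z')\|$ is at most a constant times
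\[
a_ka'_{k'}\min\big\{K^CM2^{-\delta(|l|+|l'|)},\ K^CM^{1/2-\delta},\ \mathfrak aM^{1/2}\log(KM)\big\}.
\]
Sum in $\kappa$ by Cauchy--Schwarz, and then in $l,l'$. Interpolating between the last two entries gives
\[
\sum_j\|\cB^m_{I_j}(z,z')\|\les_\epsilon\mathfrak aK^\epsilon M^{1/2-\delta(\epsilon)}.
\]
Now apply Lemma \ref{transfer}. Setting I gives (i). Setting II, summed over $\Gamma$, gives (ii).
\end{proof}

\section{Quadrilinear estimates}
Fix a unit vector $e_1$. In this section $f,g$ have norm at most $1$ and are supported in $|2\xi-e_1|\le c$. The functions $\nu,\nu'$ have norm at most $1$, satisfy $\nu(-\eta)=\overline{\nu(\eta)}$, and are supported where $|\eta|\le c$ and $\angle(\eta,\pm e_1)\le c$. We now use the signed radius $r=|\eta|\operatorname{sgn}(\eta\cdot e_1)$. Put
\[
n=\int e^{i(x\cdot\eta-tr)}\nu\,d\eta,\qquad u_f=e^{it\Delta}\mathcal F_x^{-1}f,\qquad V(t)f=\mathcal F_xe^{-it\Delta}(nu_f).
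\]
Define $V'$ from $\nu'$ in the same way, and let
\[
Q_I(f,g)=\iint_{t'<t,\ t,t'\in I}\la V(t)V'(t')f,g\ra\,dt'\,dt .
\]

\begin{prop}\label{quad}
There is a continuous nondecreasing function $\Omega$ of total increment $O(1)$, depending on $\nu,\nu'$ but unchanged by spatial translation of either wave, with the following property. If $\epsilon>0$ and a family satisfies $\max\Omega(I_j)\le a$, then
\begin{equation}\label{Q}
\sum_j|Q_{I_j}(f,g)|\les_\epsilon M^\epsilon,\qquad
\Big(\sum_j\sup_g|Q_{I_j}(f,g)|^2\Big)^{1/2}\les_\epsilon M^\epsilon a^\delta .
\end{equation}
Here $\delta$ does not depend on $\epsilon$. The second bound also holds with the supremum over $f$ instead of $g$.
\end{prop}

\subsection{Cross pairing}
Let $P$ be the frequency of $f$ plus that of $\nu$, and reverse the sign of the frequency of $\nu'$. Then
\begin{equation}\label{cross}
\la V(t)V'(t')f,g\ra=\int dP\iint e^{itE-it'E'-2i(t-t')\eta\cdot\eta'}\,\Psi(\eta)\overline{\Psi'(\eta')}\,d\eta\,d\eta',
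\end{equation}
where
\[
\Psi=f(P-\eta)\nu(\eta),\qquad\Psi'=g(P-\eta')\nu'(\eta'),\qquad E=2P\cdot\eta-r^2-r.
\]
Primed quantities refer to $\eta'$. Note that $\int\|\Psi\|^2dP\le1$, and likewise for $\Psi'$. The two sides are symmetric up to the direction of time, which plays no role. So it suffices to prove \eqref{Q}.

Fix $P$ and put $v=2|P|=1+O(c)$. Let $(h,k,\varphi)$ be cylindrical coordinates for $\eta$, with $h$ the component along $P$. We use two longitudinal coordinates $\zeta$. Either $\zeta=h$, or $\zeta=h_0$, where $h_0=h+O(k^2)$ is the small root of
\[
vh_0-h_0^2=|P|^2-|P-\eta|^2=E+r .
\]
A \emph{block} $\pi$ is given by the sign of $r$ and by dyadic sizes $|\eta|\sim\mu$ and $k/|\eta|\sim\theta$, where $\mu,\theta\les c$. Let $\chi_\pi$ be the associated smooth partition of unity, and set
\[
\kappa=\mu\theta,\qquad \ell=\mu\theta^2,\qquad p(E,\zeta)=E-(v-1)\zeta+\zeta^2 .
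\]
We have $p=(h-r)(1+r+h)$ if $\zeta=h$, and $p=h_0-r$ if $\zeta=h_0$. In both cases
\begin{equation}\label{p}
|p(E,\zeta)|\sim\ell,\qquad d\eta\sim\mu\,dE\,d\zeta\,d\varphi\qquad\text{on }\pi .
\end{equation}

For each $\theta$, partition the directions of $P$ into caps $S$ of diameter about $\theta/100$. Let $\beta_{\pi,S}(\eta)$ be a cutoff to a slightly enlarged block. We take it smooth at the scale $\mu\times\kappa\times\kappa$ and equal to $1$ on the support of $\chi_\pi$ whenever $P/|P|\in S$. For $j\in\mathbb Z^3$ let $w_{\pi,j}=\beta_{\pi,S}e^{iy_j\cdot\eta}$, where $y_j$ runs over the lattice dual to a box of these dimensions containing the support. Define the traces
\[
a_{\pi,j}(t,\zeta)=\mu^{-1/2}\int\delta(\zeta-\zeta(\eta))e^{itE}w_{\pi,j}\Psi\,d\eta .
\]
By Plancherel in $t$,
\begin{equation}\label{trace}
\|a_{\pi,j}\|^2\les\mu\iint\Big(\int|\beta_{\pi,S}\Psi|\,d\varphi\Big)^2dE\,d\zeta\les\|\beta_{\pi,S}\Psi\|^2 .
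\end{equation}
If $\Psi$ is confined to an arc in $\varphi$, we gain the length of that arc. For $\zeta=h_0$, Plancherel in the variable $|P|^2-|P-\eta|^2$ gives
\begin{equation}\label{phys}
\int|a_{\pi,j}(t,\zeta)|^2d\zeta\sim\mu^{-1}\int_\R\big|\mathcal F_x\big(u_f(s)\cdot w_{\pi,j}(D)n(t)\big)(P)\big|^2ds .
\end{equation}

\subsection{Construction of $\Omega$}
Let $W_f(x)=\int_\R|u_f(s,x)|^2ds$, let $n_\mu$ be the dyadic pieces of $n$, and set
\[
q(I)=\sum_\mu\sup_f\mu^{-2}\int_I\!\int|u_fn_\mu|^2+\sum_\pi\sup_{S,f}\mu^{-1}\int_I\!\int W_f|\beta_{\pi,S}(D)n|^2 .
\]
In the second supremum the frequencies of $f$ have directions in $2S$. This quantity is invariant under spatial translations of $n$. If $P/|P|\in S$ and $\eta$ is in the block, then $P-\eta$ has direction in $2S$. Hence \eqref{phys} implies
\begin{equation}\label{small}
\sum_\pi\int\|\1_Ia_{\pi,j}\|^2dP\les q(I)\qquad\text{if }\zeta=h_0 .
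\end{equation}

\begin{lemma}\label{div}
For every family, $\sum_jq(I_j)\les M^{3/4}$.
\end{lemma}
\begin{proof}
Write $x=(x_1,y)$, with $x_1$ along $e_1$. We first show that
\begin{equation}\label{flux}
\int W_f(\phi(y),y)\,dy\les1\qquad\text{if }|\nabla\phi|\le1.
\end{equation}
Let $\rho$ and $J$ be the mass density and current of $u_f$, convolved with $c^3\la cx\ra^{-4}$. Frequency localization gives $|u_f|^2\les\rho$ and $|J-\rho e_1|\le Cc\rho$. Hence $\frac d{dt}\int_{x_1>\phi(y)}\rho\ge\frac12\int\rho(t,\phi(y),y)\,dy$, and \eqref{flux} follows.

By orthogonality we may fix $\mu$ and the sign of $r$. For each $(j,\theta)$ choose $S$ and $f$, and let
\[
T_{j\theta}\nu=\mu^{-1/2}\1_{I_j}W_f^{1/2}\beta_{\pi,S}(D)n.
\]
By \eqref{trace} and \eqref{phys}, this operator is bounded into $L^2_{t,x}$. Its norm on functions supported in a cap of size $\theta'\le\theta$ is $\les(\theta'/\theta)^{1/2}$. Thus $\|T_{j\theta}T^*_{j'\theta'}\|\les(\theta'/\theta)^{1/2}$.

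For a second bound, consider the wave kernel localized to frequency $\mu$ and to a fixed narrow cone about $e_1$. By stationary phase, at time $s$ it is
\[
\les\mu^3\la\mu s\ra^{-1}\la\mu(x_1-\phi_s(y))\ra^{-2},
\]
where $\phi_s$ is a $1$-Lipschitz extension of a cap of the sphere $|x|=|s|$. The multipliers $\beta_{\pi,S}$ have kernels bounded in $L^1$. By \eqref{flux} and Schur's test, the kernel of $T_{j\theta}T^*_{j'\theta'}$ at times $t,t'$ has operator norm $\les|t-t'|^{-1}$. The Hilbert--Schmidt norm in time now gives
\[
\|T_{j\theta}T^*_{j'\theta'}\|\les\gamma_{jj'}^{1/2},\qquad
\gamma_{jj'}=\min\Big\{1,\frac{\min(|I_j|,|I_{j'}|)}{\operatorname{dist}(I_j,I_{j'})}\Big\}.
\]
Among the intervals at least as long as $I_j$, the $i$-th on either side is at distance at least $(i-1)|I_j|$. Hence $\sum_{j,j'}\gamma_{jj'}^{1/2}\les M^{3/2}$, and the matrix $(\gamma_{jj'}^{1/4})$ has norm $\les M^{3/4}$. The geometric mean of our two bounds gives $\sum_{j,\theta}\|T_{j\theta}\nu\|^2\les M^{3/4}\|\nu\|^2$.

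The first sum in $q$ is treated in the same way, with $T_j\nu=\mu^{-1}\1_{I_j}u_fn_\mu$. These operators are bounded by Lemma \ref{bil}(a), and the factor $|t-t'|^{-1}$ comes from the supremum of the kernel.
\end{proof}

By the lemma, the $j$-th largest value of $q$ on a family is $O(j^{-1/4})$. The function $q$ is monotone and subadditive. It tends to zero with $|I|$, because each summand does and $q(\R)<\infty$. Let $\Omega_\nu(t)$ be the supremum of $\sum q(I_j)^5$ over families in $(-\infty,t]$. This is the $5$-variation of a continuous pseudometric, so it is bounded and continuous, and $q(I)^5\le\Omega_\nu(I)$. We take $\Omega=\Omega_\nu+\Omega_{\nu'}$.

\subsection{Short time separations}
Write $\1_{s>0}=\varrho(s)+\varrho_0(s)$, where $\varrho'$ is a Schwartz function with Fourier support in $[-c,c]$ and $\varrho_0$ decays rapidly. For wave frequencies $\mu,\mu'$ we insert this splitting at $s=d(t-t')$, where $d=\mu\mu'$.

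Put $F=V'_{\mu'}f$ and $G=V_\mu g$. The term with $\varrho_0$ is at most a constant times
\[
(\mu\mu')^{-1}\|F\|_{L^2(I)}\|G\|_{L^2(I)}.
\]
We also need a bound that decays off the diagonal. Suppose $\mu\le\mu'$; the other case is symmetric. By Lemma \ref{bil}, $\int_{|\sigma|\le\sigma_0}\|\hat F\|^2\les\min(\sigma_0,\mu'^2)$. So $\|F\|_{\dot H^{-1/4}_t}\les\mu'^{1/2}$. Multiplication by $\1_I$ is bounded on $\dot H^{-1/4}$, and the Fourier transform of $\varrho_0(d\,\cdot)$ is $O(d^{-3/4}|\sigma|^{-1/4})$. The term is therefore $\les d^{-3/4}\mu'^{1/2}\mu=(\mu/\mu')^{1/4}$.

Summing over $\mu,\mu'$, the short part of $Q_I$ is bounded, for any $L\ge2$, by
\[
C\log L\Big(\sum_{\mu'}\mu'^{-2}\|V'_{\mu'}f\|^2_{L^2(I)}\Big)^{1/2}\Big(\sum_\mu\mu^{-2}\|V_\mu g\|_{L^2(I)}^2\Big)^{1/2}+CL^{-1/4}.
\]
We may assume $a\les1$ and take $L\sim(M/a)^4$. By Lemma \ref{bil}(a) and the definition of $q$, this part satisfies \eqref{Q}.

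\subsection{Almost orthogonality of the blocks}
In the remaining part, take the Fourier transform in time. Since $|\eta\cdot\eta'|\sim d$, the time frequency $\tau$ has size $d$, and we may insert a cutoff $\tilde\chi(\tau/d)$ to $|\tau|\sim d$. For each pair of blocks, split $\varrho(ds)=\sum_X\varrho_X(s)$ smoothly over dyadic $X\ge1$. Here $\varrho_X$ is supported in $|s|\sim D:=X/(\kappa\kappa')$, or in $|s|\les D$ if $X=1$. By \eqref{cross}, it remains to estimate $Q^X_I=\sum_{\pi,\pi'}\int Q^{X\pi\pi'}_IdP$, where
\[
Q^{X\pi\pi'}_I=\iiint\tilde\chi(\tau/d)\,\hat\varrho_X(2\eta\cdot\eta'-\tau)\,\hat\1_I(\tau-E)\overline{\hat\1_I(\tau-E')}\,\chi_\pi\Psi\,\overline{\chi_{\pi'}\Psi'}\,d\eta\,d\eta'd\tau .
\]

Define the \emph{imbalance} of a pair by $B=1+\kappa/\theta'+\kappa'/\theta$. Put $Y=X$ if $\zeta=h$. If $\zeta=h_0$, consider only pairs with $B\le B_0$ and put $Y=XB_0$. On the enlarged blocks and for $|s|\les D$, the function $s(\eta\cdot\eta'-\zeta\zeta')$ and its rescaled derivatives are $O(Y)$. Expand $\chi_\pi\chi_{\pi'}e^{-2is(\eta\cdot\eta'-\zeta\zeta')}$ in a Fourier series in $(\eta,\eta',s)$. This gives
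\begin{equation}\label{model}
Q^{X\pi\pi'}_I=\sum_{j=(j_1,j_2,j_3)}c_j\la\mathcal H_j\1_Ia_{\pi,j_1},\1_Ia'_{\pi',j_2}\ra,\qquad|c_j|\les Y^C\la j\ra^{-100}.
\end{equation}
For fixed $|\tau|\sim d$, the operator $\mathcal H_j$ has kernel $d^{1/2}\hat\varrho_{X,j}(2\zeta\zeta'-\tau)$ on $|\zeta|\sim\mu$, $|\zeta'|\sim\mu'$. Here $\varrho_{X,j}=\varrho_Xe^{ij_3s/CD}$ is a Mikhlin symbol with constants $O(\la j\ra^3)$. In the variables $\log|\zeta|$ and $-\log|\zeta'|$, the kernel differs by a bounded function from a convolution kernel whose multiplier is a dilate of $\varrho_{X,j}$. Thus $\|\mathcal H_j\|\les\la j\ra^3$.

\begin{lemma}\label{orth}
Fix $P$, $X$ and $L\ge2$.
\begin{enumerate}
\item[(a)] There are two collections of sets $\mathcal Z_{\pi\pi'},\mathcal Z'_{\pi\pi'}\subset\R^3$, independent of $I$ and each of overlap $O(\log^2L)$, with the following property. Restricting $\Psi,\Psi'$ to these sets changes the $Q^{X\pi\pi'}_I$ by a total of $O(X^CL^{-\delta}\|\Psi\|\|\Psi'\|)$.
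\item[(b)] For either choice of $\zeta$ and any set of admissible pairs,
\[
\sum|Q^{X\pi\pi'}_I|\les Y^C\log L\sum_j\la j\ra^{-50}\Big(\sum_\pi\|\1_Ia_{\pi,j_1}\|^2\sum_{\pi'}\|\1_Ia'_{\pi',j_2}\|^2\Big)^{1/2}+Y^CL^{-\delta}\|\Psi\|\|\Psi'\|.
\]
The sums on the right run over the blocks that occur in these pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak p$ be a real polynomial of degree at most two and let $0<\alpha\ll\beta$. The set $\{|\mathfrak p|\le\alpha\}$ consists of at most two intervals $U$, each at distance $\gtrsim|U|(\beta/\alpha)^{1/2}$ from $\{|\mathfrak p|\ge\beta\}$. So the kernel $|x-y|^{-1}$ between these sets has Hilbert--Schmidt norm $O((\alpha/\beta)^{1/4})$.

A term of \eqref{model} is a composition of three bounded operators. The first passes from $E$ to $\tau$ at fixed $\zeta$. The second passes from $\zeta^*=\tau/(2\zeta)$ to $\zeta'$ at fixed $\tau$. The third passes from $\tau$ to $E'$ at fixed $\zeta'$. In these variables each kernel is $O(\la j\ra^3|x-y|^{-1})$. Consider the chain
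\[
p(E,E/2\zeta),\qquad p(\tau,\tau/2\zeta),\qquad p(\tau,\zeta'),\qquad p(E',\zeta').
\]
Consecutive entries are the values of one polynomial, of degree at most two, at the input and output of one of the three operators. The last entry has size $\ell'$ by \eqref{p}. Therefore, restricting the first or the second entry to size $2^i\ell'$ gains a factor $2^{-\delta|i|}$. Restricting $|E|$ to size $2^id$ gains the same factor, since $|\tau|\sim d$. The same holds with the two sides exchanged.

Decompose $\chi_\pi\Psi$ according to $|E|\sim2^{i_1}d$ and $|p(E,E/2\zeta)|\sim2^{i_2}\ell'$, and similarly $\chi_{\pi'}\Psi'$. For fixed offsets $i$, these conditions determine $\pi'$ from $\eta$ and $\pi$, up to $O(1)$ choices. So we can sum over all pairs by Cauchy--Schwarz. The terms with an offset larger than $\log L$ contribute $O(Y^CL^{-\delta}\|\Psi\|\|\Psi'\|)$. This proves (a).

The same argument lets us restrict $|p(\tau,\tau/2\zeta)|/\ell'$ and $|p(\tau,\tau/2\zeta')|/\ell$ to $[L^{-1},L]$, with the same error and with no restriction on $\Psi,\Psi'$. Given $\pi,\tau,\zeta$, only $O(\log L)$ blocks $\pi'$ then remain, and symmetrically. Cauchy--Schwarz gives (b).
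\end{proof}

\subsection{Long time separations}
In this subsection $P,\pi,\pi'$ and $X\ge2$ are fixed, and $\zeta=h$. For given $\tau,E,E'$, let $\mathcal K(\tau,E,E')$ be the operator on $L^2(dh\,d\varphi)$ with kernel
\[
d^{1/2}\hat\varrho_X(G)\chi_\pi\chi_{\pi'},\qquad G=2\eta\cdot\eta'-\tau=2hh'+2kk'\cos(\varphi-\varphi')-\tau.
\]

\begin{lemma}\label{shell}
$\|\mathcal K(\tau,E,E')\|\les X^{-\delta}$.
\end{lemma}
\begin{proof}
For fixed $E$, the relation $r+r^2=vh-E$ defines $k^2=r^2-h^2=b(h)$. This function has bounded derivatives, and $|b_h|\les c\mu$, $|b_{hh}|\les c$. Define $\tilde b(h')$ in the same way from $E'$. We may restrict to one of $O(1)$ intervals on which $b\sim\kappa^2$ is monotone, and similarly for $\tilde b$. Set
\[
\Theta=\sup|b_h|\,\theta'/\kappa,\qquad \Theta'=\sup|\tilde b_{h'}|\,\theta/\kappa'.
\]
Since $\Theta\Theta'\les c^2$, we may assume by symmetry that $\Theta'\les c$. Then $|G_{h'}|\sim\mu$.

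We claim that for all $\gamma>0$
\begin{equation}\label{sub}
|\{(h',\varphi'):|G|\le\gamma\}|\les\gamma/\mu,\qquad|\{(h,\varphi):|G|\le\gamma\}|\les\gamma/(\mu'\la\Theta\ra).
\end{equation}
The first bound is now clear, and so is the second if $\Theta\ll1$. Otherwise $b_*=\sup|b_h|\gg\kappa$. As $b_h^2$ varies by $O(c\kappa^2)$, we have $|b_h|\sim b_*$ throughout. Use the transverse component $\eta^\perp\in\R^2$ as coordinate, so that $dh\,d\varphi\sim d\eta^\perp/b_*$. The Hessian of $G$ in $\eta^\perp$ is definite and of size $\mu'/b_*$. So the sublevel set has area $\les\gamma b_*/\mu'$. If $\Theta\gg1$, the gradient is close to $2\eta'^\perp$ and the area is $\les\gamma\kappa/\kappa'$. This proves \eqref{sub}. Schur's test gives $\|\mathcal K\|\les\la\Theta\ra^{-1/2}$, so we may assume that $\Theta$ is at most a small power of $X$.

By \eqref{sub} and the rapid decay of $\hat\varrho_X$, the region $|G|\ge X^{-1/2}\kappa\kappa'$ is negligible. Cut the $h$ and $h'$ lines into cells of lengths $\kappa\kappa'/\mu'$ and $\kappa\kappa'/\mu$. Each cell interacts with $O(1)$ others. Rescale the cells to unit length and put $G_0=G/(\kappa\kappa')$. The kernel becomes $X\hat\chi(XG_0)$, with $\chi$ as in Lemma \ref{radon}, and the derivatives of $G_0$ are $O(\la\Theta\ra^C)$.

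Up to sign, the normals $\partial_h\eta\times\partial_\varphi\eta$ of the two surfaces are $\mathbf n=(-b_h/2,\eta^\perp)$ and $\mathbf n'=(-\tilde b_{h'}/2,\eta'^\perp)$. Hence $|\mathcal R(G_0)|=8|\mathcal S|/(\kappa\kappa'd)$, where
\begin{align*}
\mathcal S&=(\eta'\times\mathbf n)\cdot(\eta\times\mathbf n')\\
&=(\eta\cdot\eta')\big(\eta\cdot\eta'-hh'+\tfrac14b_h\tilde b_{h'}\big)-\big(b-\tfrac12hb_h\big)\big(\tilde b-\tfrac12h'\tilde b_{h'}\big).
\end{align*}
With $\eta$ and $G$ fixed, $\partial_{h'}\mathcal S=-(\eta\cdot\eta')h+O(c\mu^2\mu')$ has size $\mu^2\mu'$. So the condition $|\mathcal R(G_0)|\les\rho$ confines $h'$ to an interval of length $O(\rho\kappa\kappa'/\mu)$. It therefore confines $\cos(\varphi-\varphi')$ to an interval of length $O(\rho)$, and $\varphi'$ to a set of measure $O(\rho^{1/2})$. On this region the first bound in \eqref{sub} gains $\rho^{1/2}$, and Schur's test gives $O(\rho^{1/4})$. On the rest, Lemma \ref{radon} gives $O((\la\Theta\ra/\rho)^CX^{-1/2})$. Take $\rho$ to be a small negative power of $X$.
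\end{proof}

\begin{lemma}\label{pair}
For every family,
\begin{enumerate}
\item[(a)] $\big(\sum_j\sup_{\|\Psi'\|\le1}|Q^{X\pi\pi'}_{I_j}|^2\big)^{1/2}\les X^{-\delta}\log^2(MX)\|\Psi\|$;
\item[(b)] $\sum_j|Q^{X\pi\pi'}_{I_j}|\les\|\Psi\|\|\Psi'\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Absorb the Jacobians and regard $\Psi$ as a function of $E$ with values in $L^2(dh\,d\varphi)$. Let $L=(MX)^C$. Split $\hat\1_I(\sigma)$, where $\sigma=\tau-E$, smoothly into a near part $|\sigma|\les\ell/L$, a middle part, and a far part $|\sigma|\gtrsim L\ell$.

For fixed $h$ the block has length $O(\ell)$ in $E$. By Young's inequality the far part changes $\1_Ia_{\pi,j}$ by $O(L^{-1/2}\|\Psi\|)$. Since $|\partial_Ew_{\pi,j}|\les\la j\ra/\ell$, evaluating $w_{\pi,j}$ at $\tau$ instead of $E$ in the near part costs $O(\la j\ra L^{-1}\|\Psi\|)$. Make these changes on both sides of \eqref{model}, and sum the series again. The errors are negligible. There remain four terms, in which the kernel is $\mathcal K(\tau,E,E')$, with $E$ or $E'$ replaced by $\tau$ on each near side.

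The near part acts as multiplication in time by a mollification $\psi_I$ of $\1_I$, and $\sum_j|\psi_{I_j}|^2\les1$. The middle part is bounded by $2/|\sigma|$, whose integral is $O(\log L)$. If the unprimed side is near, Lemma \ref{shell} bounds the term by $X^{-\delta}\log L\,\|\psi_I\Psi\|$. This is square summable over the family.

If the unprimed side is middle, fix $\sigma$ and use Minkowski's inequality. When the primed side is near, $\psi_I$ is applied to $\mathcal K(\tau,\tau-\sigma,\tau)\Psi(\tau-\sigma)$. This function has norm $\les X^{-\delta}\|\Psi\|$ and does not depend on $I$, so we can again sum squares. When the primed side is middle, we must bound $\sum_j\|\int\overline{\hat\1_{I_j}(\sigma')}v(\sigma')d\sigma'\|^2$. Here $v$ is independent of $j$, is supported in $O(\log L)$ dyadic ranges, and satisfies $\|v(\sigma')\|\les X^{-\delta}\|\Psi\|$. Apply Lemma \ref{V2} to each range.

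(b) Fix the sign of $s$. On the relevant support $|s|kk'\sim X$. Fourier analysis in $\varphi-\varphi'$ and $\log(|s|kk')$ gives
\[
e^{-2iskk'\cos(\varphi-\varphi')}=\sum_{m\in\mathbb Z}\int c(m,\gamma)e^{im(\varphi-\varphi')}(|s|kk')^{i\gamma}d\gamma .
\]
The phase $e^y\cos\varphi$ has nondegenerate Hessian, so $|c(m,\gamma)|\les X^{-1}$. For $|\gamma|\gg X$, integration by parts gives $|c(m,\gamma)|\les|\gamma|^{-10}$. In particular $\int\sup_m|c|\,d\gamma\les1$.

For fixed $m,\gamma$ we obtain a form like those in \eqref{model}, with weights $\chi_\pi k^{i\gamma}e^{im\varphi}$ and symbol $\varrho_X|s|^{i\gamma}$. By Plancherel, the traces are square summable in $m$ and over the family. The central operator has norm $O(\la\gamma\ra^3)$, so it suffices to bound it uniformly for $|\gamma|\les X$. It is a multiplicative convolution. With $D'=Dd=X/(\theta\theta')$, its Mellin multiplier at $\beta$ has the form
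\[
D'\iint e^{i[D's(\tau/d-2x)+\gamma\log|s|+\beta\log|x|]}\chi(s,x)\,ds\,dx,
\]
where $\chi$ is a bump function on $|s|,|x|\sim1$. If $|\beta|\gg D'$, integrate by parts in $x$. Otherwise the Hessian determinant has size $D'^2$, because $|\gamma|\ll D'$. In both cases the multiplier is $O(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{quad}}
Let $\mathcal N_X=(\sum_j\sup_g|Q^X_{I_j}|^2)^{1/2}$. Combine Lemma \ref{pair} with Lemma \ref{orth}(a), taking $L=(MX)^C$, and integrate in $P$. For $X=1$ use Lemma \ref{orth}(b) with $\zeta=h$ instead. We obtain
\begin{equation}\label{NX}
\mathcal N_X\les_\epsilon M^\epsilon X^{-\delta},\qquad\sum_j|Q^X_{I_j}|\les\log^C(MX).
\end{equation}
Use the second bound for $X\le M^C$ and the first for larger $X$. This proves the first estimate in \eqref{Q}. For the second estimate it suffices to show
\begin{equation}\label{NXa}
\mathcal N_X\les_\epsilon M^\epsilon X^Ca^\delta,
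\end{equation}
since this can be interpolated with \eqref{NX} and summed in $X$. Let $B_0$ be large.

\textbf{Case I}: $B\le B_0$. Use Lemma \ref{orth}(b) with $\zeta=h_0$ and $L\sim(M/a)^C$. Apply \eqref{trace} on the side of $f$, and \eqref{small} with $q(I_j)\le a^{1/5}$ on the side of $g$. These pairs contribute $\les_\epsilon M^\epsilon(XB_0)^Ca^{1/20}$.

\textbf{Case II}: $B>B_0$. Fix the dyadic size of $B$. Use Lemma \ref{orth}(b) with $\zeta=h$ and $L=(MB)^C$. We split the pairs, for each $P$, into two classes. In each class we show that one of
\[
\sum_\pi\int\|a_{\pi,j}\|^2dP,\qquad\sum_{\pi'}\int\|a'_{\pi',j}\|^2dP
\]
is $O(B^{-1/2})$, uniformly in $f,g,j$. The other is $O(1)$ by \eqref{trace}. This claim is symmetric in the two sides, so assume $\theta'\sim\kappa/B$. Call $P$ \emph{$\theta'$-heavy} if $|\nu'|^2$ has mass at least $B^{-1/2}$ within angle $C\theta'$ of $\pm P$.

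Consider first the pairs for which $P$ is not $\theta'$-heavy. Apply \eqref{trace} on the primed side, and fix the frequency $\xi=P-\eta'$ of $g$. Take the largest $\theta'$ that contributes for this $\xi$, with a corresponding $P$. Every contributing $\eta'$ lies within angle $C\theta'$ of $\pm P$. The total is therefore $\les B^{-1/2}\|g\|^2$.

The $\theta'$-heavy directions are covered by $O(B^{1/2})$ caps of radius $O(\theta')$. Fix $\pi$, which determines $\theta'$ up to $O(1)$ choices, and fix one such cap. Relative to its axis,
\[
|\eta^\perp|\sim\kappa,\qquad (P-\eta)^\perp=-\eta^\perp+O(\kappa/B).
\]
Split $\nu$ and $f$ into azimuthal sectors of angle $1/B$. Each sector of $\nu$ is matched with $O(1)$ sectors of $f$, and gains $1/B$ in \eqref{trace}. By the triangle inequality and Cauchy--Schwarz over the sectors,
\[
\int_{\rm cap}\|a_{\pi,j}\|^2dP\les B^{-1}\iint_{|\eta|\sim\mu,\ \angle(\xi,\pm\eta)\sim\theta}|f(\xi)\nu(\eta)|^2d\xi\,d\eta .
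\]
Summing over the caps and then over $\pi$ gives $O(B^{-1/2})$, as claimed.

After summation in $B$, Case II contributes $\les_\epsilon M^\epsilon X^CB_0^{-1/5}$. Taking $B_0$ to be a large multiple of a small negative power of $a$ proves \eqref{NXa}.\qed

\section{Proof of Theorem \ref{main}}
By time reversal we consider $t\ge0$. Suppose first that the data belong to every $H^k$, and work on a compact interval $[0,T]$ of existence. Split $\nu(0)=\nu^{\rm lo}+\nu^{\rm hi}$ at $|\eta|=\mu_0$, and put $\tilde\nu=\nu-\nu(0)$. Then \eqref{sys} reads
\[
i\partial_tf=A^\sharp f+A^\flat f+A[\tilde\nu]f,\qquad A^\sharp=A^{m^\sharp}[\nu^{\rm lo}],\qquad A^\flat=A^{m^\flat}[\nu^{\rm lo}]+A[\nu^{\rm hi}].
\]
Take $p_0$ from Proposition \ref{trilinear} with $\epsilon=1/100$, and fix $2<p<p_0$. Using sharp dyadic cutoffs, with $f_1=\1_{|\xi|<2}f$, define
\[
\mathcal X(I)=\sup_{\lambda\ge1}\lambda^{3/4}\|f_\lambda\|_{V^p(I)},\qquad
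\mathcal Y=\sup_\mu\max(\mu,\mu^{-1})^{1/2}\|\tilde\nu_\mu\|_{V^p([0,T])}.
\]
For smooth solutions these are finite, and $\mathcal Y$ is continuous in $T$ and vanishes at $T=0$.

\textbf{The sonic part.} Up to a constant $O(R)$, we have $A^\sharp=\sum_\alpha\chi_\alpha V^\alpha\chi_\alpha$, with $V^\alpha$ as in Section 5. In $U^2_I$, write the middle cutoff $\chi_\alpha\chi_{\alpha'}$ as a Fourier integral. This translates $f$ and one of the waves. Thus $U^2_I$ is an integrable superposition of forms covered by Proposition \ref{quad}. Moreover $\|U^1_If\|^2=-2\operatorname{Re}\la U^2_If,f\ra$. So \eqref{H} holds with a constant depending on $R$, where $\Omega$ is $\arctan t$ plus finitely many functions from Proposition \ref{quad}. The operator $A^\sharp$ acts only on $f_1$. We use \eqref{lin} with $A=A^\sharp$ for $f_1$, and with $A=0$ for the other $f_\lambda$ and for $\tilde\nu_\mu$.

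\textbf{The rest of the free wave.} By Proposition \ref{trilinear},
\begin{equation}\label{flat}
\Big|\int\la A^\flat f_{\lambda_1},g_{\lambda_2}\ra dt\Big|\les R\,\lambda^{-1+1/50}\lambda_*^{1/2}\|f_{\lambda_1}\|_{V^{p_0}}\|g_{\lambda_2}\|_{V^{p_0}}.
\end{equation}
The same holds for $A[\tilde\nu]$, with $\mathcal Y$ in place of $R$. After multiplication by the weight $(\lambda_2/\lambda_1)^{3/4}$, the coefficient is $O(\lambda^{-1/5})$. So all but finitely many pairs $(\lambda_1,\lambda_2)$ have a small total contribution.

For each remaining pair let $Y_I$ be the corresponding block of $\int_IA^\flat dt$. Testing \eqref{flat} on step functions gives $\sum_j\|Y_{I_j}\|\les RM^{2/p_0}$. Hence, for any $\gamma>0$, we can split $[0,T]$ into $O_{R,\gamma}(1)$ intervals on all of whose subintervals $\|Y_I\|\le\gamma$. On such an interval, for unit step functions with $M_1$ and $M_2$ steps, the form is
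\[
\les\min\{\gamma(M_1+M_2),\ R(M_1M_2)^{1/p_0}\}.
\]
By \eqref{steps}, its norm on $V^p\times V^p$ tends to zero with $\gamma$.

\textbf{The a priori bound.} For small $\gamma$ depending on $R$, the term $A^\flat f$ can now be absorbed. On each of $O_R(1)$ intervals $I=[t_0,t_1]$,
\[
\mathcal X(I)\les_R\sup_\lambda\lambda^{3/4}\|f_\lambda(t_0)\|+\mathcal Y\,\mathcal X(I).
\]
Therefore $\mathcal X:=\mathcal X([0,T])\les_R\|u_0\|_{H^1}$, as long as $\mathcal Y$ is below a threshold depending only on $R$. For the wave, \eqref{sys} and Proposition \ref{trilinear}(i) give
\[
\|\tilde\nu_\mu\|_{V^p}\les\mu\sum_{\lambda\gtrsim\max(1,\mu)}(\lambda+\mu^{-1})^{1/100}\lambda^{-7/4}\mathcal X^2\les\min(\mu,\mu^{-1})^{1/2}\mathcal X^2.
\]
For small $\varepsilon_R$, a continuity argument yields, uniformly in $T$,
\begin{equation}\label{apriori}
\mathcal X\les_R\|u_0\|_{H^1},\qquad\mathcal Y\les_R\|u_0\|_{H^1}^2 .
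\end{equation}

\textbf{Scattering.} Test the equation for $f_{\lambda_2}$, with $\lambda_2>1$, against a constant unit vector. By \eqref{flat}, the frequencies $\lambda_1\gtrsim\lambda_2$ contribute $\les_R\lambda_2^{-5/4+1/50}\mathcal X$. If $\lambda_1\ll\lambda_2$, then $\mu\sim\lambda_2$, and $\tilde\nu$ contributes $\les\lambda_2^{-3/2+1/50}\mathcal X\mathcal Y$. For the free wave, the improved bound in Proposition \ref{trilinear}(i) gives $R\lambda_2^{-3/2+1/100}\lambda_1^{1/4}\mathcal X$. Summing in $\lambda_1$,
\begin{equation}\label{smooth}
\sup_t\|f_\lambda(t)-f_\lambda(0)\|\les_R\lambda^{-6/5}\|u_0\|_{H^1}.
\end{equation}

The bounds \eqref{apriori} and \eqref{smooth} imply the two estimates of the theorem. They also bound the solution in $H^1\times L^2$, so it is global. By local well-posedness, all these bounds pass to general data in $H^1\times L^2$. Each $f_\lambda$ and each $\tilde\nu_\mu$ has finite $p$-variation on $[0,\infty)$, and hence a limit as $t\to\infty$. By \eqref{apriori} and \eqref{smooth}, the dyadic series for $f(t)-f(0)$ and $\tilde\nu(t)$ converge uniformly in $t$, in the norms corresponding to $H^1$ and $L^2$. Thus $(e^{-it\Delta}u,e^{it|D|}N)$ converges in $H^1\times L^2$.\qed

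\end{document}
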